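\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rk}{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\Ppc}{\P_{p_c}}
\newcommand{\conn}{\longleftrightarrow}
\newcommand{\hits}{\longrightarrow}
\newcommand{\vep}{\varepsilon}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Cp}{Cap}

\begin{document}
\title[Hitting probabilities for long-range percolation]{Hitting probabilities of arbitrary sets for mean-field long-range percolation}
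\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study critical percolation on $\Zd$ with edge probabilities of order $|x-y|^{-d-\alpha}$, where $d>3\min\{2,\alpha\}$. Assuming two-point function asymptotics, Hulshof showed that the critical cluster and critical branching random walk leave a large cube with comparable probabilities. We prove that they hit \emph{every} set, from \emph{every} starting point, with comparable probabilities, for all $\alpha>0$. The result is unconditional if $d>3\alpha$ or if $d$ exceeds an absolute constant. In general it needs only an upper bound on the two-point function, which is also necessary. We characterize the hitting probabilities by a nonlinear Wiener test. It reduces to a Riesz capacity formula when $\alpha\ge4$, and that formula fails when $\alpha<4$.
\end{abstract}
\maketitle

{\small\noindent\emph{MSC 2020.} 60K35, 60J80, 82B43.

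\noindent\emph{Key words and phrases.} Long-range percolation, branching random walk, one-arm exponent, intersection equivalence, capacity.}

\section{Introduction and main result}

Critical long-range percolation (LRP) above its upper critical dimension is expected to resemble critical branching random walk (BRW). One test of this is the \emph{one-arm probability}, the probability of leaving the cube $Q_r:=\{x\in\Zd:|x|\le r\}$, where $|\cdot|$ is the supremum norm. Hulshof \cite{Hul} proved that it has order $r^{-(4\wedge\alpha)/2}$ in both models. He assumed that $\alpha\ne2$, that $d>3(2\wedge\alpha)$, and that the percolation two-point function has the order of the random walk Green's function. The lower bound for LRP is from \cite{HHH}.

We show that the agreement between the two models has nothing to do with the shape of the target. Here is a simple version of the result.

\begin{thm*}
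There is an absolute constant $d_0$ with the following property. If $d>3\alpha$ or $d\ge d_0$, then every critical long-range percolation model on $\Zd$ with parameter $\alpha$ satisfies
\[
c\,\P(\text{BRW from $x$ hits }A)\le\Ppc(x\conn A)\le C\,\P(\text{BRW from $x$ hits }A)
\]
for all $A\subseteq\Zd$ and $x\in\Zd$, with $C\ge c>0$ independent of $A$ and $x$.
\end{thm*}

To give the full statement we first define the models.

\begin{defn}\label{def:D}
A \emph{one-step distribution with parameter} $\alpha\in(0,\infty)$ is a probability distribution $D$ on $\Zd$ that is invariant under permutations and sign changes of the coordinates and satisfies
\[
c_1|x|^{-d-\alpha}\le D(x)\le c_2|x|^{-d-\alpha}\qquad\text{for }|x|\ge k_0,
\]
for some $c_1,c_2>0$ and some integer $k_0\ge1$.
\end{defn}

In BRW, particles reproduce according to an offspring law with mean one and finite positive variance, and children are displaced from their parents by independent steps with law $D$. We write $\{x\hits A\}$ for the event that the BRW started from one particle at $x$ has a particle in $A$.

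In LRP, the edges $\{x,y\}$ are open independently with probabilities $1\wedge pD(y-x)$. We write $p_c$ for the critical point, and $\{x\conn A\}$ for the event that the cluster of $x$ meets $A$.

Throughout we assume $d>3(2\wedge\alpha)$. Define
\[
\Phi(r):=\begin{cases}r^{2\wedge\alpha}&\text{if }\alpha\ne2,\\ r^2/\log_2(1+r)&\text{if }\alpha=2,\end{cases}
\qquad G(r):=\frac{\Phi(r)}{r^d},\qquad T(r):=\frac{r^d}{\Phi(r)^2}.
\]
For $x\in\Zd$ we put $G(x):=G(|x|\vee1)$ and $T(x):=T(|x|\vee1)$.

\begin{thm}[LRP and BRW hit all sets alike]\label{thm:main}
Let $\alpha\in(0,\infty)$ and $d>3(2\wedge\alpha)$, and let $D$ satisfy Definition~\ref{def:D}. Suppose that at least one of the following holds:
\begin{enumerate}
\item[(i)] $d>3\alpha$;
\item[(ii)] $d\ge d_0$, where $d_0$ is an absolute constant;
\item[(iii)] $D$ is sufficiently spread out in the sense of \cite{HHS}, for example $D(x)\propto(\|x/\Lambda\|_2\vee1)^{-d-\alpha}$ with $\Lambda$ large;
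\item[(iv)] $\Ppc(0\conn x)\le CG(x)$ for some $C$ and all $x$.
\end{enumerate}
Then, uniformly in $A\subseteq\Zd$ and $x\in\Zd$,
\[
\Ppc(x\conn A)\asymp\P(x\hits A).
\]
\end{thm}

We prove this by showing that both sides are, up to constants, the smallest solution of the same deterministic inequality.

A \emph{dyadic cube} is a set $Q=\Zd\cap2^j(m+[0,1)^d)$ with $j\ge0$ and $m\in\Zd$. Its side is $r_Q:=2^j$, and we put
\[
\kappa_Q(z):=(r_Q+\dist(z,Q))^{-d-\alpha},\qquad L:=8(2k_0)^d+\sup_Qr_Q^\alpha\|\kappa_Q\|_1<\infty .
\]
Let $\Wcal_0$ consist of the unit cubes in $[-8,8)^d$. For $j\ge1$, let $\Wcal_j$ consist of the dyadic cubes of side $2^j$ in $[-2^{j+3},2^{j+3})^d\setminus[-2^{j+2},2^{j+2})^d$. These \emph{Whitney cubes} partition $\Zd$. We write $\langle f,g\rangle:=\sum_zf(z)g(z)$.

\begin{defn}\label{def:W}
Let $A\subseteq\Zd$ and $w:\Zd\to[0,1]$. A dyadic cube $Q$ is \emph{heavy} if it is a single point of $A$, or if $\langle\kappa_Q,w\rangle\ge L\Phi(r_Q)^{-2}$. Put $\cp(Q):=T(r_Q)$ if $Q$ is heavy. Otherwise define $\cp(Q)$ recursively by
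\[
\frac1{\cp(Q)}=\frac1{T(r_Q)}+\frac1{\sum_{Q'}\cp(Q')},
\]
where $Q'$ runs over the dyadic children of $Q$, and $\cp(Q):=0$ if the sum is zero or empty. Let $\rho(Q):=\cp(Q)/T(r_Q)\in[0,1]$. The \emph{Wiener sum} at the origin is
\[
W[A,w](0):=\sum_{P\text{ Whitney}}G(r_P)\cp(P)=\sum_{P\text{ Whitney}}\frac{\rho(P)}{\Phi(r_P)},
\]
and $W[A,w](x):=W[A-x,w(x+\cdot)](0)$.
\end{defn}

\begin{thm}[A nonlinear Wiener test]\label{thm:W}
Under the assumptions of Theorem~\ref{thm:main}, let $u_A(x)$ be either $\Ppc(x\conn A)$, or $\P(x\hits A)$ for BRW with Poisson offspring. The following hold for every $A\subseteq\Zd$.

\emph{(a)} $u_A\ge c\,W[A,u_A]$.

\emph{(b)} If $w:\Zd\to[0,1]$ satisfies $W[A,w]\le Mw$, then $u_A\le C_Mw$.

\noindent The constants do not depend on $A$ or $w$.
\end{thm}

For a finite measure $\nu$ on $\Zd$ let $\mathcal E(\nu):=\sum_{y,y'}\nu(y)\nu(y')/T(y-y')$. Let $1/\Cp(A)$ be the infimum of $\mathcal E$ over probability measures on $A$. For $\alpha>2$ this is the Riesz capacity of index $d-4$.

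\begin{cor}\label{cor}
Under the assumptions of Theorem~\ref{thm:main} the following hold, uniformly in $r\ge1$, $x$ and $A$.

\emph{(a)} For all $\alpha>0$, $\Ppc(0\conn Q_r^c)\asymp r^{-(4\wedge\alpha)/2}$.

\emph{(b)} If $\alpha\ge4$, then
\[
\Ppc(x\conn A)\asymp\sum_{j\ge0}G(2^j)\Cp\big(A\cap(x+Q_{2^j})\big).
\]

\emph{(c)} If $\alpha<4$ and $r_*$ solves $r_*^{\alpha}T(r_*)=r^d$, then $\Ppc(x\conn Q_r)\asymp T(r_*)G(x)$ for $|x|\ge2r_*$.
\end{cor}

We add some comments on these results and on earlier work.

\begin{rk}
Corollary~\ref{cor}(a) contains the main percolation theorem of \cite{Hul}, with a weaker hypothesis or none. It includes $\alpha=2$, $d>6$, where the order is $1/r$ and not $(\log r)/r$ as was suggested in \cite{Hul}. In part (c) we have $r_*/r\to\infty$, while $\Cp(Q_r)\asymp T(r)$. So the formula in (b) holds for all sets if and only if $\alpha\ge4$. For example, when $2<\alpha<4$ the cube $Q_r$ behaves like a set of capacity $r^{d(d-4)/(d+\alpha-4)}$.
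\end{rk}

\begin{rk}
Taking $A$ to be a point shows that (iv) is necessary for the conclusion of Theorem~\ref{thm:main}. One expects (iv) to hold whenever $d>3(2\wedge\alpha)$. We do not prove this, and we do not compute $d_0$. The theorem thus remains conditional when $7\le d<d_0$, $\alpha\ge d/3$ and $D$ is not spread out.
\end{rk}

\begin{rk}
The closest earlier result is due to Schapira \cite{Sch}; see also \cite{ASS2}. For finite-range percolation with $d>6$ and a mean-field two-point function, he showed that the cluster and BRW hit distant sets with comparable probabilities. The finite-range one-arm exponent is due to Kozma and Nachmias \cite{KN}, and first-order asymptotics are in \cite{BH,CCFK}.

Branching capacity was introduced by Zhu \cite{Zhu}, compared with Riesz capacity in \cite{ASS1}, and studied for stable walks in \cite{Aur}. Continuum analogues of Corollary~\ref{cor}(b) go back to \cite{DL,Lab}. For $\alpha<4$, Corollary~\ref{cor}(c) shows that Theorem~\ref{thm:main} cannot be proved by comparing both models with Riesz capacity. Heavy cubes account for the difference: they are regions from which $A$ is likely to be reached by one long edge.
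\end{rk}

\begin{rk}
We borrow several ideas. The entropy method of Lemma~\ref{lem:ent} is due to Dewan and Muirhead \cite{DM} and was developed in \cite{Hut22,EGPS}; we use it with a perturbation that varies in space. The recursion in Definition~\ref{def:W} is the series--parallel law for capacity on a tree, as in Lyons \cite{Lyo}. Removing edges in order of length, and the bootstrap for $d>3\alpha$ in the appendix, come from Hutchcroft \cite{HutI}. The two-point estimate in Proposition~\ref{prop:in}(b) was proved in many cases in \cite{CS,CS2,Liu,HutII}. We include a proof because we need it for every $D$ in Theorem~\ref{thm:main}.
\end{rk}

\subsection{Notation and definitions}
Constants $c,C$ depend only on $d$, $D$ and the offspring law, and may change from line to line. We use freely that $\Phi(1)=1$ and
\[
\lambda^{1\wedge\alpha}\le\Phi(\lambda r)/\Phi(r)\le\lambda^{2\wedge\alpha}\qquad(\lambda\ge1).
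\]
In particular $\Phi(r)\le r^\alpha$ and $\Phi(r)^3\le r^d$ for $r\ge1$, and $G*G\asymp1/T$.

\subsubsection*{Common notation for both models}
Unless stated otherwise BRW has Poisson offspring, and we put $J:=D$. For LRP we put $J(0):=0$ and $J(x):=-\log(1-p_cD(x))$ for $x\ne0$. Here $p_cD(x)<1$, by comparison with $\mathbb Z^2$ if $d\ge2$ and by \cite{NS} if $d=1$.

Let $0\le J'(y,z)\le J(z-y)$. In the \emph{$J'$-model} of BRW, a particle at $y$ has Poisson$(J'(y,z))$ many children at $z$, each joined to it by an arrow. In the $J'$-model of LRP, each ordered pair $(y,z)$ independently carries Poisson$(J'(y,z))$ many arrows. Different kernels are coupled by thinning.

Let $\Ccal'(x)$ be the set of vertices (for BRW, particles) reached from $x$ along arrows. Let $\tau'(x,y)$ be the expected number of them at $y$, and let $u'_A(x)$ be the probability that one of them is in $A$. We drop the primes when $J'=J$. A cluster exploration examines each pair in only one direction. Hence, for LRP, $\Ccal(x)$ has the law of the critical cluster of $x$, and the set of points that reach $A$ has the law of the union of the critical clusters meeting $A$.

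Paths are self-avoiding. For $J''\le J'$, cutting a path at its last or first arrow outside the $J''$-model gives, in operator notation,
\begin{equation}\label{e:BK}
u'_A\le u''_A+\tau'(J'-J'')u''_A,\qquad u'_A\le u''_A+\tau''(J'-J'')u'_A .
\end{equation}
The same holds with $\tau',\tau''$ in place of $u'_A,u''_A$. For LRP this follows from the BK inequality, and for BRW from the branching property. We refer to both as ``BK''. We also use the tree-graph inequality \cite{AN}: for $\mu\ge0$,
\begin{equation}\label{e:tree}
\E[\mu(\Ccal(x))^2]\le\tau\big((\tau\mu)^2\big)(x).
\end{equation}

\subsubsection*{Truncation and killing}
Fix $j_0$ with $2^{j_0}\ge k_0$. Split $\Zd$ into the shells $Q_{2^j}\setminus Q_{2^{j-1}}$, $j>j_0$, and a last shell $Q_{2^{j_0}}$. Remove the mass of $J$ at unit speed, shell by shell from infinity inwards, and proportionally within each shell. This defines
\[
J_t=J-\int_0^t\pi_s\,ds,\qquad0\le t\le\bar t:=\|J\|_1,
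\]
where $\pi_t$ is the normalized restriction of $J$ to the current shell. Let $R_t$ be the outer radius of that shell, and define $\xi_t$ by $\Phi(\xi_t)=1/t$. Then
\[
R_t\asymp t^{-1/\alpha},\qquad R_t\le C\xi_t,\qquad\|\pi_t\|_\infty\le CR_t^{-d}.
\]
For $t>\bar t$ put $J_t:=0$ and $R_t:=0$.

For $q:\Zd\to[0,\infty)$, the symbol $\tau^q_t$ refers to the kernel $e^{-q(y)}J_t(z-y)$, and $u_A^q$ refers to $e^{-q(y)}J(z-y)$. We omit indices that are zero. For constant $q=\vep$ we write $\chi_t^\vep:=\sum_y\tau_t^\vep(0,y)$.

\begin{prop}\label{prop:in}
For BRW, and for LRP under any of \emph{(i)--(iv)}, there are $\zeta\in(0,1)$ and $t_0\in(0,1\wedge\bar t\,)$ such that:

\emph{(a)} $1\le t\chi_t\le1+Ct^\zeta$ and $\sum_x\tau_t(x)e^{c|x|/\xi_t}\le C/t$ for $0<t\le\bar t$;

\emph{(b)} $\tau(x)\asymp G(x)$;

\emph{(c)} $1/\chi_t^\vep\ge1/\chi_t+c\vep$ for $0\le t\le t_0$ and $0<\vep\le1$. In particular $\chi^\vep\le C/\vep$.
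\end{prop}

\subsection{The structure of this paper}
Section~\ref{sec:lb} proves Theorem~\ref{thm:W}(a). Section~\ref{sec:ub} states a self-improving upper bound, Proposition~\ref{prop:key}, and derives the remaining main results from it. Section~\ref{sec:key} proves that proposition subject to Claim~\ref{claim}, which is proved in Section~\ref{sec:claim}. Proposition~\ref{prop:in} is proved in Appendix~\ref{app}.

\section{Proof of the lower bound in Theorem \ref{thm:W}}\label{sec:lb}

We begin with some properties of Definition~\ref{def:W}. Clearly $W[A,w]$ is increasing in $A$ and in $w$. Also $1/\cp(Q)\le1/T(r_Q)+1/\cp(Q')$ for each child $Q'$ of $Q$. Hence
\begin{equation}\label{e:heavysub}
\cp(P)\ge cT(r_Q)\qquad\text{whenever $Q\subseteq P$ is heavy.}
\end{equation}

Fix a Whitney cube $P$. Call a dyadic cube $Q\subseteq P$ \emph{exposed} if it is not strictly contained in a heavy subcube of $P$. For such $Q$ put
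\begin{equation}\label{e:mu}
\mu_P(Q):=\cp(Q)\prod_{Q\subsetneq Q'\subseteq P}(1-\rho(Q')).
\end{equation}
If $Q$ is not heavy, then $\cp(Q)$ is $1-\rho(Q)$ times the total capacity of its children. So $\mu_P$ is additive. Spreading its mass uniformly over each maximal heavy subcube of $P$ makes it a measure of total mass $\cp(P)$.

Along the chain from such a subcube up to $P$, the ratios $\mu_P(Q)/T(r_Q)$ form a telescoping sum equal to one. Therefore
\begin{equation}\label{e:energy}
\sum_{Q\text{ exposed}}\frac{\mu_P(Q)^2}{T(r_Q)}=\cp(P).
\end{equation}
Two points at distance at most $2^j$ lie in equal or adjacent dyadic cubes of side $2^j$. Also $\sum_{Q\ni y,y'}1/T(r_Q)\le C/T(y-y')$. So every measure $\nu$ on $P$ satisfies
\begin{equation}\label{e:dyadic}
\mathcal E(\nu)\asymp\sum_{Q\subseteq P}\nu(Q)^2/T(r_Q).
\end{equation}
For $\nu=\mu_P$, the subcubes of a maximal heavy cube $B$ contribute at most $C\mu_P(B)^2/T(r_B)$ to this sum. Thus $\mathcal E(\mu_P)\le C\cp(P)$.

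\begin{proof}[Proof of Theorem~\ref{thm:W}(a)]
Take $w=u:=u_A$. By translation it suffices to work at the origin. Let $n$ be the first index with $\sum_{r_P\le2^n}\rho(P)\ge1$, or a sufficiently large index if there is none. Then
\[
\sum_{r_P\le2^n}\rho(P)\le C\qquad\text{and}\qquad\sum_{r_P\le2^n}G(r_P)\cp(P)\ge c\,W[A,u](0).
\]
Put $\mu:=\theta\sum_{r_P\le2^n}\mu_P$ and $g:=\tau\mu$, where $\theta$ is a small constant. It suffices to prove $u(0)\ge cg(0)$.

\emph{Step 1: two estimates on $\mu$.} For any $v$ and $y$, either $|v|$ or $|v-y|$ is at least $|y|/2$. So \eqref{e:tree} gives
\[
\E[\mu(\Ccal(0))^2]\le C\sum_{y,y'}\mu(y)\mu(y')G(y)\Big(\frac1{T(y')}+\frac1{T(y-y')}\Big).
\]
We have $\sum_{y'}\mu(y')/T(y')\le C$ by the choice of $n$. If $y\in P$ and $|y-y'|\ge r_P$, then $T(y-y')\ge cT(y')$. The remaining $y'$ lie in boundedly many Whitney cubes $P'$, all with $r_{P'}\asymp r_P$. Since $1/T\asymp G*G$, Cauchy--Schwarz shows that each such pair $(P,P')$ contributes at most $C\theta^2G(r_P)(\mathcal E(\mu_P)+\mathcal E(\mu_{P'}))$. Altogether,
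\begin{equation}\label{e:second}
\E[\mu(\Ccal(0))^2]\le Cg(0).
\end{equation}

Every dyadic cube has $\mu(Q)\le C\theta T(r_Q)$. Inside a Whitney cube this follows from \eqref{e:mu}. Any other dyadic cube is a union of smaller Whitney cubes, boundedly many of each size. Moreover, for a dyadic cube $B$ of side $r$,
\begin{equation}\label{e:Gkappa}
(G*\kappa_B)(y)\le Cr^{-\alpha}G(r+\dist(y,B)).
\end{equation}
Summing over dyadic distances from $B$ gives
\begin{equation}\label{e:kappag}
\langle\kappa_B,g\rangle\le C\theta r^{-\alpha}\sum_{j\ge0}\Phi(2^jr)^{-1}\le C\theta\,\Phi(r)^{-2}.
\end{equation}

\emph{Step 2: setting aside some arrows.} The measure $\mu$ lives on disjoint heavy cubes $B$, and $\mu\le\theta\Phi(r_B)^{-2}$ on $B$. If $B$ is not a point of $A$, then $V_B:=\langle\kappa_B,u\rangle\ge L\Phi(r_B)^{-2}$. For $y$ in such a cube put
\[
J^\circ(y,z):=\mu(y)\kappa_B(z)\one_{\{|z-y|\ge k_0\}}/V_B,
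\]
and put $J^\circ(y,\cdot):=0$ for all other $y$. For small $\theta$ we have $J^\circ\le J$. Let $J':=J-J^\circ$.

By construction $J^\circ u\le\mu$, and by \eqref{e:kappag} $J^\circ g\le C\theta\mu$. So \eqref{e:BK} gives $u'\ge u-g$ and $\tau'\mu\ge(1-C\theta)g$. We fix $\theta$ so small that, for all such $B$,
\begin{equation}\label{e:thinned}
\tau'\mu\ge g/2\qquad\text{and}\qquad\langle\kappa_B,u'\rangle\ge V_B/2 .
\end{equation}
By the choice of $L$, the points $z$ with $|z-y|<k_0$ have total $\kappa_B$-weight at most $V_B/8$.

\emph{Step 3: putting the arrows back.} We first treat LRP. Let $I'$ be the set of points that reach $A$ in the $J'$-model, and let $X_B:=\sum_{z\in I'}\kappa_B(z)$. By monotonicity and the BK inequality for undirected percolation,
\[
\P(z,z'\in I')\le u(z)u(z')+\tau(z-z').
\]
By \eqref{e:Gkappa}, with $r=r_B$,
\[
\E[X_B^2]\le V_B^2+Cr^{-2\alpha}G(r)\le V_B^2+C\Phi(r)^{-4}\le CV_B^2 .
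\]
By \eqref{e:thinned} and the Paley--Zygmund inequality, the increasing event $F_B:=\{X_B\ge V_B/4\}$ has probability at least $c$. When $B$ is a point of $A$, let $F_B$ be the sure event. Put
\[
Z:=\sum_B\one_{F_B}\,\mu(\Ccal'(0)\cap B).
\]
Harris' inequality and \eqref{e:thinned} give $\E Z\ge cg(0)$, and \eqref{e:second} gives $\E[Z^2]\le Cg(0)$.

Condition on the $J'$-model. Either $\Ccal'(0)$ meets $A$, or the number of $J^\circ$-arrows from $\Ccal'(0)$ to $I'$ is Poisson with mean at least $Z/8$. Hence
\[
u(0)\ge\E[1-e^{-Z/8}]\ge\E\Big[\frac Z{8+Z}\Big]\ge\frac{(\E Z)^2}{8\E Z+\E[Z^2]}\ge cg(0).
\]

For BRW take $Z:=\mu(\Ccal'(0))$. Suppose that $\Ccal'(0)$ misses $A$. Then the number of its $J^\circ$-children whose progeny hits $A$ is conditionally Poisson, with mean $\sum_{y\in\Ccal'(0)}J^\circ u(y)\ge7Z/8$. So the same chain of inequalities applies.
\end{proof}

\section{Proof of the upper bound in Theorem \ref{thm:W}}\label{sec:ub}

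The next proposition lets us improve any bound of the form $u_A\le Kw$.

\begin{prop}\label{prop:key}
For every $\delta>0$ there is $C_\delta$ such that the following holds in both models. If $w:\Zd\to[0,1]$, $K\ge1$ and $u_A\le Kw$, then
\[
u_A\le(C_\delta+\delta K)\,W[A,w].
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:W}(b) subject to Proposition~\ref{prop:key}]
By monotone convergence and the monotonicity of $W$, we may take $A$ finite and nonempty. By \eqref{e:heavysub}, $Mw\ge c\max_{a\in A}G(\cdot-a)$. On the other hand $u_A\le C\sum_{a\in A}G(\cdot-a)$. Hence $K:=1\vee\sup(u_A/w)$ is finite. The proposition with $\delta=1/(2M)$ gives $K\le1\vee(MC_\delta+K/2)$. So $K\le1\vee2MC_\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The functional $W$ is the same for both models. By Theorem~\ref{thm:W}(a), the hitting probability of either model can serve as $w$ in Theorem~\ref{thm:W}(b) for the other. This proves the theorem for Poisson offspring.

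Consider an offspring law with generating function $f$, and put $F(s):=1-f(1-s)$. The hitting probability is the smallest $v:\Zd\to[0,1]$ with $v=1$ on $A$ and $v\ge F(D*v)$ off $A$. The function $F$ is increasing, and $s-F(s)\asymp s^2$ on $[0,1]$. So for two offspring laws and $K$ large,
\[
F_2(1\wedge Ks)\le1\wedge KF_1(s)\qquad(0\le s\le1).
\]
Hence $v_2\le1\wedge Kv_1$, and symmetrically.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We start with (b). If $\alpha\ge4$, the choice of $L$ implies that the only heavy cubes are the points of $A$, whatever $w$ is. So Theorem~\ref{thm:W}(a), and Proposition~\ref{prop:key} with $w\equiv1$, give $u_A\asymp W[A,1]$. By Thomson's principle on the dyadic tree, $1/\cp(P)$ is the minimum of the right side of \eqref{e:dyadic} over probability measures on $A\cap P$. Thus $\cp(P)\asymp\Cp(A\cap P)$. Now (b) follows because $\Cp$ is monotone and subadditive.

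For the upper bounds in (a) and (c), let $A=Q_r^c$ and $A=Q_r$ respectively. Take $w(x):=\omega(h_x)$, where $h_x:=1+\dist(x,A)$. In (a) let $\omega(h):=h^{-(4\wedge\alpha)/2}$. In (c) let
\[
\omega(h):=\begin{cases}h^{-\alpha/2}&\text{if }1\le h\le r,\\ (r^dh^{-d-\alpha})^{1/2}&\text{if }r\le h\le r_*,\\ T(r_*)G(h)&\text{if }h\ge r_*.\end{cases}
\]
For a cube $Q$ and $h:=r_Q+\dist(Q,A)$ we claim that
\[
\langle\kappa_Q,w\rangle\le C\omega(h)/\Phi(r_Q)+C\omega(h)^2 .
\]
Indeed, the points at distance at least $h/2$ from $A$ contribute at most $Cr_Q^{-\alpha}\omega(h)$. The other points contribute at most $Ch^{-\alpha}$, which suffices in (a), and in (c) when $h\le r$. In (c) with $h\ge r$ they contribute at most $Ch^{-d-\alpha}(r^d+h^d\omega(h))$, which also suffices.

So every heavy cube has $\Phi(r_Q)\omega(h)\ge c$. Consequently, a Whitney cube around $x$ with $r_P\le h_x/32$ has zero capacity unless $\Phi(r_P)\omega(h_x)\ge c$. This gives
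\[
W[A,w](x)\le Cw(x)+C/\Phi(h_x).
\]
The right side is at most $Cw(x)$ in (a), and also in (c) when $|x|=O(r_*)$. In (c) all heavy cubes lie in $Q_{Cr_*}$. So for larger $|x|$ we have $W[A,w](x)\le CT(r_*)G(x)\le Cw(x)$. Theorem~\ref{thm:W}(b) now gives both upper bounds.

For the lower bounds we use $u_A\ge cW[A,\one_A]$. By \eqref{e:heavysub} we may take $r$ large. In (a), the case $\alpha\ge4$ follows from (b). If $\alpha<4$, the Whitney cubes with $r_P\le r$ have $\langle\kappa_P,\one_A\rangle\ge cr^{-\alpha}$, so one of them is heavy and has $\Phi(r_P)\le Cr^{\alpha/2}$. In (c), a cube of side $\ell\ge r$ containing $0$ has $\langle\kappa_Q,\one_A\rangle\ge cr^d\ell^{-d-\alpha}$. It is therefore heavy when $\ell$ is a small multiple of $r_*$, and \eqref{e:heavysub} completes the proof.
\end{proof}

\section{The proof of Proposition \ref{prop:key}}\label{sec:key}

We cover the part of $A$ near the starting point by cubes of substantial relative capacity, and replace each piece of $A$ by a smooth source. This loses a factor $K$. We then kill the model around these cubes. The killing reduces $K$ to $\delta K$, at a cost that does not involve $K$. The first lemma measures that cost.

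\begin{lem}\label{lem:ent}
For all $A$ and $q\ge0$, we have $u_A\le2u_A^q+C\tau^q(q^2)$.
\end{lem}

\begin{proof}
Explore $\Ccal(x)$ breadth first, revealing at each step all arrows out of one vertex. For a vertex at $y$, the relative entropy of the killed step with respect to the original one is
\[
\bar t\,\big(1-e^{-q(y)}-q(y)e^{-q(y)}\big)\le\bar t\,q(y)^2/2 .
\]
By the chain rule, the relative entropy of the first $n$ steps is at most $C\tau^q(q^2)(x)$. Relative entropy dominates squared Hellinger distance. So $(\sqrt{\P(E)}-\sqrt{\P^q(E)})^2\le C\tau^q(q^2)(x)$ for the event $E$ that $A$ is found within $n$ steps. Let $n\to\infty$.
\end{proof}

Let $S$ be disjoint from $A$. The \emph{initial segment} of a path to $A$ consists of its arrows up to and including the first one that leaves $S$. It is empty if the path starts outside $S$. Let $F_t(y)$ be the probability that there is a path from $y$ to $A$ whose initial segment lies in the $J_t$-model.

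\begin{lem}\label{lem:ladder}
Let $M:=\sup\{u_A(z):\dist(z,S)\le R_t\}$. Then for $y\in S$,
\[
F_t(y)\le CMe^{-c\dist(y,S^c)/\xi_t}.
\]
Moreover,
\begin{equation}\label{e:tail}
\tau_t(x)\le Ce^{-c|x|/\xi_t}\sup_{|y|\ge|x|/4}\tau_t(y).
\end{equation}
The proof uses only part \emph{(a)} of Proposition~\ref{prop:in}.
\end{lem}

\begin{proof}
Let $s\ge t$. Cut a path at the last arrow of its initial segment that is not in the $J_{2s}$-model. By BK,
\[
F_s\le F_{2s}+\tau_s\one_S(J_s-J_{2s})F_{2s}.
\]
The function $\tau_s*(J_s-J_{2s})$ has mass at most $C$, and mass at most $Ce^{-c\ell/\xi_s}$ outside $Q_\ell$.

Let $h:=\dist(y,S^c)$. Since $F_t\le M$ on $S$, we may assume $h\ge\xi_t$. Put
\[
f_j:=\sup\{F_{2^jt}(z):\dist(z,S^c)\ge2^{-j/4}h\}.
\]
As $\xi_{2^jt}\le2^{-j/2}\xi_t$, we get $f_j\le Cf_{j+1}+CM\exp(-c2^{j/4}h/\xi_t)$. Also $f_j=0$ once $2^jt\ge\bar t$. Therefore
\[
f_0\le M\sum_{j\ge0}C^{j+1}\exp(-c2^{j/4}h/\xi_t)\le C'Me^{-ch/\xi_t}.
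\]

The bound \eqref{e:tail} is trivial for $|x|\le4R_t$. Otherwise run the same argument inside the $J_t$-model, with $A=\{x\}$ and $S=Q_{|x|/2}$. For BRW use expected numbers of paths in place of probabilities.
\end{proof}

The next lemma is an estimate of Keller--Osserman type, with an extra term for long edges. Write
\[
V_rw(x):=\sum_zw(z)(r+|z-x|)^{-d-\alpha}.
\]

\begin{lem}\label{lem:KO}
For every $\delta>0$ there is $C_\delta$ such that $\dist(x,A)>r\ge1$ implies
\[
u_A(x)\le C_\delta/\Phi(r)+\delta\,\Phi(r)V_ru_A(x).
\]
\end{lem}

\begin{proof}
Write $u=u_A$, and for $0<s\le r$ let $m(s):=\max\{u(y):|y-x|\le r-s\}$. We claim that for all large $N$,
\begin{equation}\label{e:KOrec}
m(s)\le\frac{CN^2}{\Phi(s)}+\frac CN\Big(m(s/2)+(r/s)^{d+\alpha}\Phi(r)V_ru(x)\Big).
\end{equation}
Since $m\le1$, iterating this from $s=r$ with $N$ large proves the lemma.

Put $t:=N/\Phi(s)$ and $\vep:=N^2/\Phi(s)$. We may assume $\vep\le1$. Note that $s/\xi_t\ge\sqrt N$, so $R_t\le s/4$. Let $|y-x|\le r-s$ and $S:=y+Q_{s/4}$. Lemma~\ref{lem:ent} and Proposition~\ref{prop:in}(c) give $u(y)\le2u^\vep(y)+C\vep$. By BK,
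\[
u^\vep(y)\le F_t(y)+\sum_{y'\in S}\sum_z\tau^\vep(y,y')(J-J_t)(z-y')u(z).
\]
Lemma~\ref{lem:ladder} bounds the first term by $Ce^{-c\sqrt N}m(s/2)$. The terms with $|z-y|\le s/2$ sum to at most $C(t/\vep)m(s/2)$. For the other $z$ we have $r+|z-x|\le C(r/s)|z-y'|$, so they contribute at most $C\vep^{-1}(r/s)^{d+\alpha}V_ru(x)$. This proves \eqref{e:KOrec}.
\end{proof}

Put $\sigma_Q:=r_Q^\alpha\kappa_Q$. This function has bounded total mass.

\begin{lem}\label{lem:source}
Let $Q$ be a dyadic cube of side $r$, let $A\subseteq Q$ and $K\ge1$, and suppose that
\[
\sum_{\dist(z,Q)\le r}u_A(z)\le Kr^{d+\alpha}\Phi(r)^{-2}.
\]
Then for every $q\ge0$ and every $x$ with $\dist(x,Q)>2r$,
\[
u_A^q(x)\le CKT(r)\Big(\tau^q\sigma_Q(x)+G(r)e^{-c\dist(x,Q)/r}\Big).
\]
\end{lem}

\begin{proof}
Let $M:=\sup\{u_A(y):\dist(y,Q)>r\}$. Then $V_ru_A\le CM/\Phi(r)+K/\Phi(r)^2$ everywhere. So Lemma~\ref{lem:KO}, with a small $\delta$, gives $M\le CK/\Phi(r)$.

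Let $S:=\{y:\dist(y,Q)>2r\}$ and $t:=N/\Phi(r)$, with the constant $N\ge1$ so large that $R_t\le r$. By Lemma~\ref{lem:ladder},
\[
F_t(z)\le CK\Phi(r)^{-1}e^{-c\dist(z,Q)/r}\qquad\text{if }\dist(z,Q)>r,
\]
and $F_t\le u_A$ everywhere. In particular $\|F_t\|_1\le CKr^{d+\alpha}\Phi(r)^{-2}$.

Cut a path of the killed model at the last arrow of its initial segment that is not in the $J_t$-model. This gives
\[
u_A^q\le F_t+\tau^q\one_S(J-J_t)F_t .
\]
Let $y\in S$ and $h:=\dist(y,Q)$. Separating the jumps that are shorter and longer than $h/2$, we get
\[
(J-J_t)F_t(y)\le\frac{CKt}{\Phi(r)}e^{-ch/r}+Ch^{-d-\alpha}\|F_t\|_1\le CKT(r)\sigma_Q(y).
\]
The lemma follows, since $1/\Phi(r)=T(r)G(r)$.
\end{proof}

The last ingredient says that weak killing on many scales accumulates.

\begin{claim}\label{claim}
There is $b>0$ with the following property. Let $a_0,\dots,a_n\in[0,1]$, and suppose that $q\ge a_j/\Phi(2^j)$ on $z+Q_{2^j}$ for each $j\le n$. Then for $|x-z|\ge2^n$,
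\[
\tau^q(x,z)\le CG(x-z)\exp\Big(-b\sum_{j\le n}a_j\Big).
\]
\end{claim}

\begin{proof}[Proof of Proposition~\ref{prop:key} subject to Claim~\ref{claim}]
We work at the origin and write $W:=W[A,w](0)$. Decrease $b$ so that $e^b<2^{1\wedge\alpha}$. Put
\[
\eta:=b/8,\qquad\eta':=2^{-(d+1)m}\eta,
\]
where the integer $m$ will depend on $\delta$. Constants $C$ do not depend on $m$.

Let $n\le\infty$ be the first index such that some $P\in\Wcal_n$ has $\rho(P)\ge\eta'$. If $n=0$, then $u_A(0)\le1\le W/\eta'$ and we are done. Assume $n\ge1$. Then the cubes of $\Wcal_0$ miss $A$.

\emph{Step 1: the far part of $A$.} Suppose that $n<\infty$, and let $A'$ be the part of $A$ in Whitney cubes of side at least $2^n$. The cubes of $\Wcal_{n-1}$ are not heavy, so $V_{2^n}u_{A'}(0)\le CK\Phi(2^n)^{-2}$. By Lemma~\ref{lem:KO}, for any $\delta'>0$,
\begin{equation}\label{e:far}
u_{A'}(0)\le\frac{C_{\delta'}+C\delta'K}{\Phi(2^n)}\le\frac{C_{\delta'}+C\delta'K}{\eta'}\,W .
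\end{equation}

\emph{Step 2: the choice of killing.} Fix $P\in\Wcal_j$ with $1\le j<n$, and put $\ell:=r_P$. Let $\mathcal S$ be the set of maximal dyadic subcubes of $P$ with $\rho\ge\eta$. They cover $A\cap P$. Let $\mathcal U$ be the set of their strict ancestors in $P$. The cubes of $\mathcal U$ have $\rho<\eta$, so they are not heavy, and all cubes of $\mathcal S\cup\mathcal U$ are exposed. Define
\[
a(Q):=1\wedge\frac{\rho(Q)}{\eta'},\qquad
\Sigma(Q):=\sum_{Q\subsetneq Q'\subseteq P}a(Q'),\qquad
q:=\max_{Q\in\mathcal U}\frac{a(Q)}{\Phi(r_Q)}\one_{\{\dist(\cdot,Q)\le2r_Q\}}.
\]

For $Q'\in\mathcal U$ we have $a(Q')\ge\rho(Q')/\eta$, so $e^{-ba(Q')/2}\le e^{-4\rho(Q')}\le(1-\rho(Q'))^2$. By \eqref{e:mu},
\begin{equation}\label{e:sig1}
\cp(Q)\,e^{-b\Sigma(Q)/4}\le\mu_P(Q)\qquad\text{for }Q\in\mathcal S\cup\mathcal U .
\end{equation}
From a cube to its parent, $\rho$ decreases by a factor of at most $2^{d+1}$. So the first $m$ ancestors of a cube in $\mathcal S$ have $\rho\ge\eta'>\rho(P)$. Hence
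\begin{equation}\label{e:sig2}
\Sigma(Q)\ge m\qquad\text{for }Q\in\mathcal S .
\end{equation}

Next we show that
\begin{equation}\label{e:sig3}
\tau^q\sigma_Q(0)+G(r_Q)e^{-c\ell/r_Q}\le CG(\ell)e^{-b\Sigma(Q)}\qquad\text{for }Q\in\mathcal S\cup\mathcal U .
\end{equation}
Suppose that $\dist(y,Q)\le2^ir_Q\le\ell$. Then $|y|\ge3\ell$. For each strict ancestor $Q'\subseteq P$ of side at least $2^ir_Q$, we have $q\ge a(Q')/\Phi(r_{Q'})$ on $y+Q_{r_{Q'}}$. So Claim~\ref{claim} gives
\[
\tau^q(0,y)\le CG(\ell)e^{-b(\Sigma(Q)-i)}.
\]
The $i$th dyadic shell around $Q$ has $\sigma_Q$-mass at most $C2^{-\alpha i}$, so the sum over $i$ converges. The points with $\dist(y,Q)>\ell$ contribute at most $CG(\ell)(r_Q/\ell)^\alpha$. The second term in \eqref{e:sig3} is at most $CG(\ell)r_Q/\ell$. Since $\Sigma(Q)\le\log_2(\ell/r_Q)$, this proves \eqref{e:sig3}.

\emph{Step 3: the cost and the gain.} We have $q^2\le C\eta'^{-2}\sum_{Q\in\mathcal U}\cp(Q)^2T(r_Q)^{-1}\sigma_Q$. So \eqref{e:sig3}, \eqref{e:sig1} and \eqref{e:energy} give
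\[
\tau^q(q^2)(0)\le C\eta'^{-2}G(\ell)\sum_{Q\in\mathcal U}\frac{\mu_P(Q)^2}{T(r_Q)}\le C\eta'^{-2}G(\ell)\cp(P).
\]

The parent of each $Q\in\mathcal S$ is not heavy, and $u_{A\cap Q}\le Kw$. So Lemma~\ref{lem:source} applies to $A\cap Q$, with $CK$ in place of $K$. Using $T(r_Q)\le\cp(Q)/\eta$ and \eqref{e:sig1}--\eqref{e:sig3},
\[
u^q_{A\cap P}(0)\le CKG(\ell)\sum_{Q\in\mathcal S}\cp(Q)e^{-b\Sigma(Q)}\le CKe^{-bm/2}G(\ell)\cp(P).
\]
By Lemma~\ref{lem:ent},
\[
u_{A\cap P}(0)\le C\big(\eta'^{-2}+Ke^{-bm/2}\big)G(r_P)\cp(P).
\]
Sum this over $P$ and add \eqref{e:far}. Choosing first $m$ large and then $\delta'$ small completes the proof.
\end{proof}

\section{The proof of Claim \ref{claim}}\label{sec:claim}

Let $N$ be a large constant. Define $a(t):=a_j/(16N^2)$ if $t\le t_0$ and $2^{j-1}<2N\xi_t\le2^j$ with $0\le j\le n$. Put $a(t):=0$ otherwise. Then $q\ge a(t)t$ on $z+Q_{2N\xi_t}$. Let
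\[
X_t(y):=\sum_v\tau^q_t(v,y)\le\chi_t .
\]

\emph{Step 1: one scale.} Let $|y-z|\le N\xi_t$ and $\vep:=a(t)t$. Lower $q$ to $\vep\one_{y+Q_{N\xi_t}}$, and compare with the constant killing $\vep$ by \eqref{e:BK}. Proposition~\ref{prop:in}(a) and (c) give
\[
X_t(y)\le\chi^\vep_t+\vep\chi_t\sum_{|v|>N\xi_t}(J_t*\tau_t)(v)\le\frac{\chi_t}{1+c\vep\chi_t}+\frac CN\vep\chi_t^2 .
\]
Since $\vep\chi_t\asymp a(t)$, this is at most $\chi_t(1-c_0a(t))$ for large $N$, with $c_0>0$ independent of $N$. Hence, for every $y\in\Zd$,
\begin{equation}\label{e:onescale}
X_t(y)\le\chi_t\Big(1-c_0a(t)+c_0a(t)\frac{|y-z|}{N\xi_t}\Big).
\end{equation}

\emph{Step 2: all scales.} Let $X:=X_t(z)$ and $Y:=\sum_v|v-z|\tau_t^q(v,z)$. By \eqref{e:BK} both are locally Lipschitz in $t>0$, and $-\partial_t\tau^q_t\le\tau^q_t\pi_t\tau^q_t$. Using \eqref{e:onescale}, $R_t\le N\xi_t/2$ and Proposition~\ref{prop:in}(a), we get
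\[
-\partial_tX\le\chi_t\Big(\big(1-\tfrac12c_0a\big)X+\frac{c_0a}{N\xi_t}Y\Big),\qquad
-\partial_tY\le\chi_t\big(Y+C\xi_tX\big).
\]
Change time to $s:=\int_t^{\bar t}\chi_v\,dv$. Then $\tilde X:=e^{-s}X$ and $\tilde Y:=e^{-s}Y$ satisfy
\[
\tilde X'\le-\tfrac12c_0a\tilde X+\frac{c_0a}{N\xi}\tilde Y,\qquad\tilde Y'\le C\xi\tilde X,\qquad(\tilde X,\tilde Y)(0)=(1,0).
\]
The off-diagonal coefficients are nonnegative, so the comparison principle applies. Put
\[
\bar X:=\exp\Big(-\tfrac14c_0\int_0^sa\Big),\qquad\bar Y:=\tfrac14N\xi\bar X .
\]
This pair is a supersolution for large $N$, because $(\log\xi)'\ge c$ and $a\le N^{-2}$. We now fix $N$. Proposition~\ref{prop:in}(a) gives $e^s\le C/t$ and $\chi_t\ge1/t$. Therefore
\begin{equation}\label{e:L1}
tX_t(z)\le C\exp\Big(-c\int_t^{\bar t}a(v)\frac{dv}v\Big).
\end{equation}

\emph{Step 3: the pointwise bound.} Put $\Sigma:=\sum_ja_j\le n+1$ and $\ell:=|x-z|$. We may assume that $\Sigma$ is large. Choose $t$ with $2N\xi_t=2^{n-\Sigma/2}$. Then $t\le t_0$, and \eqref{e:L1} gives $tX_t(z)\le Ce^{-c\Sigma}$. By \eqref{e:BK},
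\[
\tau^q(x,z)\le\tau_t(z-x)+\sum_y\tau(y-x)\psi(y),\qquad\psi:=(J-J_t)\tau^q_t(\cdot,z).
\]
The terms with $|y-x|>\ell/2$ sum to at most $CG(\ell)\,tX_t(z)$. For the other $y$, \eqref{e:tail} gives
\[
\psi(y)\le C\ell^{-d-\alpha}/t+CtG(\ell)e^{-c\ell/\xi_t},
\]
and $\tau(y-x)$ sums to at most $C\Phi(\ell)$ over these $y$. These terms and $\tau_t(z-x)$ therefore total at most $CG(\ell)(\xi_t/\ell)^{1\wedge\alpha}$. Since $\xi_t/\ell\le2^{-\Sigma/2}$, the claim follows. \qed

\appendix
\section{The proof of Proposition \ref{prop:in}}\label{app}

We use the differential inequalities of Aizenman and Newman \cite{AN}. Consider a symmetric translation-invariant kernel with summable two-point function $\tau'$. Let $\dot\tau'$ be the derivative of $\tau'$ when the kernel is increased in the direction of a symmetric probability distribution $\pi$. Then
\begin{equation}\label{e:AN}
\tau'*(\pi-H)*\tau'\le\dot\tau'\le\tau'*\pi*\tau' .
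\end{equation}
Here $H:=0$ for BRW, and $H:=\tau'\cdot(\tau'*\pi*\tau')$ for LRP. Indeed, for LRP Russo's formula gives
\[
\dot\tau'(x)=\sum_{y,z}\pi(z-y)\,\P\big(y\in\Ccal'(0),\ z\conn x\text{ off }\Ccal'(0)\big).
\]
Given $\Ccal'(0)$, the last connection has probability between $\tau'(x-z)-\sum_{v\in\Ccal'(0)}\tau'(v-z)\tau'(x-v)$ and $\tau'(x-z)$. The tree-graph inequality then gives \eqref{e:AN}.

The kernel $e^{-\vep}J$ is dominated by a model with $p<p_c$, so $\chi^\vep<\infty$ by \cite{AB}. Also $\chi^\vep\to\infty$ as $\vep\downarrow0$, by \cite{AN}. Below, $H_t$ denotes $H$ for the pair $(\tau_t,\pi_t)$, and Fourier integrals are normalized integrals over $[-\pi,\pi]^d$.

\subsubsection*{The triangle across long edges}
We first show that for LRP each of (i)--(iv) implies
\begin{equation}\label{e:T}
h_t:=\|\tau_t^{*3}*\pi_t\|_\infty\le Ct^\zeta\qquad\text{for some }\zeta\in(0,1).
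\end{equation}

Under (iv) this follows from $\tau^{*3}(x)\le C\Phi(|x|\vee1)^3(|x|\vee1)^{-d}$.

Under (i), fix a small $\vep>0$ and let $y(t):=1/\chi_t^\vep$. Then $y(0)>0$, and \eqref{e:AN} gives $y'\ge e^{-\vep}(1-Ct^{d/\alpha}y^{-3})$. On an interval $(0,c]$ that does not depend on $\vep$, this is at least $1/2$ as long as $y\ge t/4$. So $y\ge t/2$ there. Letting $\vep\downarrow0$ gives $h_t\le\chi_t^3\|\pi_t\|_\infty\le Ct^{d/\alpha-3}$.

For (ii) and (iii) we may assume $D(0)=0$. We use the infrared bound of Heydenreich, van der Hofstad and Sakai \cite[Theorem 1.1 and Section 2]{HHS}:
\begin{equation}\label{e:IR}
0\le\sum_x\P_p(0\conn x)e^{ik\cdot x}\le\frac C{1-\hat D(k)}\qquad\text{for }p_c/2\le p<p_c .
\end{equation}
It holds under (iii). More generally, it holds whenever $\|D\|_\infty$ and $\int\hat D^2/(1-\hat D)^3$ are below a small absolute constant.

We check the latter condition under (ii). The orbit of any $x\ne0$ under the lattice symmetries contains $d$ linearly independent vectors. So $D$ is a mixture of uniform distributions on sets $\{\pm v_1,\dots,\pm v_d\}$ with independent $v_i\in\Zd$. In particular $\|D\|_\infty\le1/(2d)$. For uniform $k$, the Fourier transform of each of these distributions has the law of $Z_d:=d^{-1}\sum_i\cos k_i$. By Cauchy--Schwarz and Jensen,
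\[
\Big(\int\frac{\hat D^2}{(1-\hat D)^3}\Big)^2\le\E[Z_d^4]\,\E[(1-Z_d)^{-6}]\le d^{-2}\,\E[(1-Z_{13})^{-6}]\qquad(d\ge13).
\]
The last expectation is finite, so \eqref{e:IR} holds for every $D$ once $d\ge d_0$.

Since $1-\hat D(k)\ge c|k|^{2\wedge\alpha}$, letting $p\uparrow p_c$ in \eqref{e:IR} gives $h_t\le C\int|k|^{-3(2\wedge\alpha)}|\hat\pi_t(k)|$. Now \eqref{e:T} follows from H\"older's inequality, because $|\hat\pi_t|\le1$ and $\int\hat\pi_t^2\le CR_t^{-d}$.

From here on we treat both models together. In both, $\|H_t\|_1\le Ct^\zeta$.

\subsubsection*{Proof of part (a)}
By \eqref{e:AN}, $\partial_t(1/\chi_t^\vep)$ lies between $e^{-\vep}(1-Ct^\zeta)_+$ and $1$. Integrating and letting $\vep\downarrow0$ gives $1\le t\chi_t\le1+Ct^\zeta$.

Fix $t$, let $m:=c_0/\xi_t$ with $c_0$ small, and put $S_s:=\sum_x(\cosh(mx_1)-1)\tau_s(x)$ for $t\le s\le\bar t$. Then $S_{\bar t}=0$. Iterating \eqref{e:BK} shows that, as $s$ decreases, $S_s$ remains finite and continuous for as long as it stays bounded. Also
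\[
-\partial_sS_s\le(2\chi_s+S_s)S_s+Cm^2R_s^2(\chi_s+S_s)^2 .
\]
As long as $sS_s\le\xi_s^2/\xi_t^2$, Gr\"onwall's inequality for $s^2S_s$ gives
\[
s^2S_s\le Cm^2\int_s^{\bar t}R_v^2\,dv\le Cm^2s\xi_s^2 .
\]
For small $c_0$ this improves the assumed bound, which therefore holds down to $s=t$. The exponential moment bound follows by symmetry. We may now use \eqref{e:tail}.

\subsubsection*{A lower bound on the second moment}
Put $U_t:=t^2\sum_xx_1^2\tau_t(x)$ and $\beta_t:=\sum_xx_1^2\pi_t(x)\asymp R_t^2$. We show that
\begin{equation}\label{e:var}
U_t\ge ct\xi_t^2\qquad\text{for small }t.
\end{equation}
Integrate the upper bound in \eqref{e:AN}, and use $(x+y+z)^2\le3(x^2+y^2+z^2)$. This gives $x_1^2\tau_t(x)\le(\tau_t*\Gamma_t)(x)$ for a function $\Gamma_t\ge0$ with
\[
\|\Gamma_t\|_1\le CI_t,\qquad I_t:=\int_t^{\bar t}\Big(\frac{U_s}{s^2}+\frac{\beta_s}s\Big)ds .
\]
By \eqref{e:T}, $\sum_xx_1^2H_t(x)\le Ct^\zeta I_t$. So the lower bound in \eqref{e:AN} yields
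\[
-\partial_tU_t\ge\beta_t-Ct^{\zeta-1}(U_t+tI_t).
\]
By part (a), $U_t+tI_t\le Ct\xi_t^2$. If $\alpha\le2$, the error term is $o(\beta_t)$, and integration gives \eqref{e:var}.

Let $\alpha>2$, so that $t\xi_t^2=1$, and put $\gamma:=1-2/\alpha$. If $\liminf_{t\downarrow0}U_t=0$, integration gives
\[
U_t+ct^\gamma\le C\int_0^ts^{\zeta-1}(U_s+sI_s)\,ds .
\]
A bound $U_t\le Ct^a$ with $0\le a\le\gamma$ implies $tI_t\le Ct^a$, and hence $U_t+ct^\gamma\le Ct^{a+\zeta}$. Starting from $a=0$, we reach a contradiction after finitely many steps. This proves \eqref{e:var}.

\subsubsection*{A weak infrared bound}
Let $f_t(k):=t\hat\tau_t(k)$. It is nonnegative because $\tau_t$ is positive definite. We show that
\begin{equation}\label{e:WIR}
f_t(k)\le Ct\Phi(1/|k|)+Ct^\zeta .
\end{equation}
For small $k\ne0$ define $t_k$ by $|k|\xi_{t_k}=c_3$, where $c_3$ is a small constant. Part (a), \eqref{e:var} and the inequality $1-\cos y\ge y^2/2-y^4/24$ give $f_{t_k}(k)\le1-c$.

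For $k$ bounded away from $0$, the same bound holds at all small times. This follows from $\tau_t(x+e)\ge c\tau_t(x)$, valid for unit vectors $e$ and small $t$. For these $k$ we take $t_k$ to be a small constant.

In both cases $t_k\asymp1/\Phi(1/|k|)$, and we may take $t_k^\zeta$ small compared with the gap $c$. For $t\ge t_k$, \eqref{e:WIR} is trivial. For $t<t_k$, in the time $s=\log(t_k/t)$, \eqref{e:AN} gives
\[
f'\le-f+f^2+Ct^\zeta .
\]
So $f$ stays below $1-c$. Then $f'\le-cf+Ct^\zeta$, which gives $\int f\,ds\le C$. Gr\"onwall's inequality now gives $f\le C(e^{-s}+t^\zeta)$, which is \eqref{e:WIR}.

By \eqref{e:WIR} and $f_t\le C$, we can fix a large even $n$ such that
\begin{equation}\label{e:int}
\int f_t(k)^n\big(1+t\Phi(1/|k|)+\xi_t|k|\big)^2\le C\xi_t^{-d}\qquad\text{for }0<t\le\bar t.
\end{equation}

\subsubsection*{The upper bound in part (b)}
For $0<s\le t$ let
\[
y(s):=\|(t\tau_t)^{*n}*\tau_s\|_\infty=((t\tau_t)^{*n}*\tau_s)(0)=\int f_t^n\hat\tau_s .
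\]
By \eqref{e:AN}, $-y'\le\int f_t^n\hat\tau_s^2$. By \eqref{e:WIR}, $\hat\tau_s^2\le C\Phi(1/|k|)^2+Cs^{\zeta-1}\hat\tau_s$. So Gr\"onwall's inequality and \eqref{e:int} give $y(s)\le C\xi_t^{-d}/t$. The case $t=\bar t$ shows that $\tau$ is bounded.

Fix $s>0$ and let $K:=\sup_x\tau_s(x)/G(x)$, which is finite by part (a). Let $N$ be a large constant. For large $x$ choose $t$ with $\xi_t=|x|/N$. If $t<s$, then \eqref{e:tail} gives $\tau_s(x)\le Ce^{-cN}KG(x)$. Otherwise, with $\Pi:=\tau_t*(J-J_t)$, iterating \eqref{e:BK} gives
\[
\tau_s\le\sum_{i<n}\Pi^{*i}*\tau_t+\Pi^{*n}*\tau_s .
\]
The last term is at most $y(s)\le C_NG(x)$. In each of the other terms, evaluated at $x$, some factor has displacement at least $|x|/(2n)$. If it is a factor $\tau_t$, then \eqref{e:tail} bounds the contribution by $Ce^{-cN}KG(x)$. If it is a factor $J-J_t$, the contribution is at most $C\chi_t^2|x|^{-d-\alpha}\le CG(x)$.

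For large $N$ we conclude that $K\le C_N+K/2$. Letting $s\downarrow0$ gives $\tau\le CG$.

\subsubsection*{The lower bound in part (b)}
Let $t$ be a small time at which the removal of a shell is completed. There is $\Delta\asymp t$ with $n\Delta\le t/2$ such that $\pi_s$ equals a fixed distribution $\pi$ on $(t-n\Delta,t)$. Put $s_i:=t-i\Delta$. By \eqref{e:AN},
\[
\tau_{s_{i+1}}\ge\Delta\,\tau_{s_i}*\pi*\tau_t-\int_{s_{i+1}}^{s_i}\tau_s*H_s*\tau_s\,ds .
\]
Iterating this $n$ times gives, with $\varphi:=(t\tau_t)^{*(n+1)}*\pi^{*n}$,
\begin{equation}\label{e:iter}
\tau\ge\frac ct\,\varphi-\sum_{i<n}(\Delta\,\pi*\tau_t)^{*i}*\int_{s_n}^t\tau_s*H_s*\tau_s\,ds .
\end{equation}

We have $0\le\hat\varphi\le Cf_t^n$, and $\hat\varphi\ge c$ for $|k|\le c/\xi_t$ by part (a). So $\varphi(0)\ge c\xi_t^{-d}$. By \eqref{e:int}, $\varphi(0)-\varphi(x)\le C|x|^2\xi_t^{-d-2}$. Given a large $x$, we can therefore choose $t$ as above with $\xi_t\asymp|x|$ and $\varphi(x)/t\ge cG(x)$.

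It remains to bound the subtracted term in \eqref{e:iter}. Its factors $\tau_s$, $\pi$ and $H_s$ have masses at most $C/t$, $1$ and $Ct^\zeta$. At distance at least $c|x|$, each is bounded by $C|x|^{-d}$ times its mass bound. For $\tau_s$ this follows from $\tau\le CG$. For $H_s$ it follows from $H_s\le C|x|^{-2d}t^{-3}$ at such distances, after decreasing $\zeta$ if necessary. In each convolution some factor has displacement at least $c|x|$. So the subtracted term is at most $Ct^\zeta G(x)$. This proves $\tau(x)\ge cG(x)$ for large $x$, and $\tau$ is positive everywhere.

\subsubsection*{Proof of part (c)}
By part (b) we can fix a shell whose distribution $\pi$ satisfies $(\tau^{*3}*\pi)(0)\le1/2$. Choose $t_0$ so small that $J_{t_0}\ge c\pi$. For $t\le t_0$ and $\vep\le1$, the lower bound in \eqref{e:AN} in the direction $\pi$ gives $\partial_\vep(1/\chi_t^\vep)\ge c$. Integrating in $\vep$ completes the proof. \qed

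\end{document}
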